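\documentclass[11pt]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{times}

\let\oldendproof\endproof
\def\endproof{\qed\oldendproof}
\newcommand{\T}{^{\mathsf T}}

\begin{document}

\title{Paired Problems and Superpolylogarithmic Savings\\ for Clique and Coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We show that maximum clique, maximum independent set, and graph coloring can be approximated in randomized polynomial time to within a factor of $O(n/2^{(2-\epsilon)\sqrt{\log n}})$, for every constant $\epsilon>0$. The previous ratio for all three problems was $O(n(\log\log n)^2/\log^3 n)$, and it was open whether more than a polylogarithmic factor could be saved over the trivial ratio $n$. We obtain a superpolylogarithmic saving deterministically as well. For fixed $k$, we color $k$-colorable graphs in polynomial time with $n^{1-\Omega(1/\log k)}$ colors, where earlier algorithms used $n^{1-\Theta(1/k)}$. These results come from a tradeoff that resembles the paired problems of Eppstein: given a graph with weights on its vertices, we find either a large independent set or a way to move more weight onto every heavy independent set.
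\end{abstract}

\section{Introduction}

A single vertex approximates the maximum clique of an $n$-vertex graph to within a factor of $n$, and giving each vertex its own color does the same for coloring. Unless P${}={}$NP, neither ratio can be improved to $n^{1-\epsilon}$~\cite{Has99,Zuc07}. How much less than $n$ is achievable? The best algorithms known to us, by Halld\'orsson for coloring in 1993~\cite{Hal93} and by Feige for clique in 2004~\cite{Fei04}, save a factor of about $\log^3 n$. The hardness results exclude only savings of $2^{(\log n)^{3/4+\epsilon}}$~\cite{KP06}. This has left open whether the true threshold has the form $n/\mathrm{polylog}\,n$ (see~\cite{EH03,KP06} for discussion of this gap). We show that it does not: a factor of $2^{\Omega(\sqrt{\log n})}$ can be saved.

Our algorithm has a parallel in Eppstein's study of \emph{paired approximation problems}~\cite{Epp10}, in which two tasks are posed on one input and an algorithm may choose which to carry out. His algorithms compute one object, a depth-first search forest, and examine one of its statistics, such as the number of leaves. A large value yields a good solution to one task and a small value yields a good solution to the other, so no input is hard for both.

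We use a similar tradeoff to attack a single problem, by pairing it with a task whose solution makes the original problem easier. The first task is to find a large independent set. The second is to take a weighting of the vertices and produce new weightings that place more weight on an unknown optimal independent set. The object we compute is a positive semidefinite matrix, and the statistic is a high norm of its rows. If some such matrix has small rows, it yields an independent set. If all of them have large rows, duality yields the new weightings. The weight of a set is bounded, so the second outcome can occur only a few times in succession before the first is forced.

\subsection{New Results}

All logarithms are binary, and $\alpha(G)$ denotes the independence number of $G$. Our randomized algorithms always return a valid solution, which meets the stated bound with high probability. For every constant $\epsilon>0$ we prove the following.

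\medskip\noindent
\textbf{Graphs with large independent sets.}
If $\alpha(G)\ge n/k$, then an independent set of size $\Omega(n^{(1-\epsilon)/(\log k+O(1))})$ can be found in randomized time $k^{O(\log k)}n^{O(1)}$, or in deterministic time $n^{O(\log k)}$ (Theorem~\ref{thm:large}).

\medskip\noindent
\textbf{Clique and independent set.}
Both problems can be approximated in randomized polynomial time to within a factor of $O(n/2^{(2-\epsilon)\sqrt{\log n}})$. In deterministic polynomial time we achieve $O(n/2^{c(\log n)^{1/3}})$ for any constant $c$ (Theorems~\ref{thm:rand} and~\ref{thm:det}).

\medskip\noindent
\textbf{Coloring.}
The same two ratios hold for coloring (Theorem~\ref{thm:color}). For fixed $k$, a $k$-colorable graph can be colored with $O(n^{1-(1-\epsilon)/(\log k+O(1))})$ colors in deterministic polynomial time (Theorem~\ref{thm:kcolor}). This improves the earlier bounds for all sufficiently large $k$, though not for small values such as $k=3$.

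\medskip\noindent
\textbf{Lift-and-project relaxations.}
After $O(\sqrt{\log n})$ rounds, the semidefinite hierarchy of Lov\'asz and Schrijver has integrality gap $O(n/2^{(2-\epsilon)\sqrt{\log n}})$ for independent set (Corollary~\ref{cor:gap}). By a known lower bound, the exponent is optimal up to a factor of $O(\sqrt{\log\log n})$.

\subsection{Related Work}

Earlier algorithms for these problems also rest on tradeoffs. Boppana and Halld\'orsson~\cite{BH92} find either a large independent set or a large clique, and delete the clique in the second case. Feige~\cite{Fei04} replaces the cliques by more general subgraphs that are known to contain little of the optimal solution. In our tradeoff, the second outcome multiplies the weight of the optimal solution by a constant.

Two ingredients of our proof come from elsewhere. The first is that the entries of a positive semidefinite matrix have nonnegative odd moments, so that negative entries must be offset by positive ones of comparable or greater size. Kelley and Meka~\cite{KM23} used this positivity to obtain density increments in sets without arithmetic progressions. It was carried over to matrices in~\cite{KLM24}, and Abboud et al.~\cite{AFKLM24} used it to pass from polylogarithmic to superpolylogarithmic savings in combinatorial Boolean matrix multiplication. Lemma~\ref{lem:odd} is an inequality of the same kind. The second ingredient is the conditioning or reweighting of a semidefinite relaxation, as used for coloring by Chlamt\'a\v{c}~\cite{Chl07} and by Arora and Ge~\cite{AG11}, and for other problems in~\cite{BRS11,BKS17}. Our reweighting step is a dual form of conditioning, which avoids the cost of solving many levels of a hierarchy.

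The previous bounds for the individual problems are as follows.

\medskip\noindent
\textbf{Clique and independent set.}
These problems are exchanged by complementing the graph. The ratio $O(n/\log^2 n)$ of~\cite{BH92} was improved to $O(n(\log\log n)^2/\log^3 n)$ in~\cite{Fei04}. When $\alpha(G)\ge n/k$ for a constant $k$, the algorithms of~\cite{BH92} and of Alon and Kahale~\cite{AK98} find independent sets of size $n^{\Theta(1/k)}$. When $k$ is polylogarithmic, Feige's algorithm finds one of size $\Omega((\log n/\log\log n)^2)$; ours finds one of size $n^{\Omega(1/\log\log n)}$. Khot and Ponnuswami~\cite{KP06} rule out the ratio $n/2^{(\log n)^{3/4+\epsilon}}$, for clique and for coloring, unless NP has randomized quasipolynomial-time algorithms. We do not close the remaining gap between the exponents $1/2$ and $3/4$.

\medskip\noindent
\textbf{Coloring.}
For general graphs, Halld\'orsson's ratio~\cite{Hal93} is $O(n(\log\log n)^2/\log^3 n)$. For $k$-colorable graphs with $k$ fixed, Wigderson~\cite{Wig83} used $O(n^{1-1/(k-1)})$ colors, and Karger, Motwani, and Sudan~\cite{KMS98} used $\tilde O(n^{1-3/(k+1)})$. The improvement of Halperin, Nathaniel, and Zwick~\cite{HNZ02} also has an exponent of the form $1-\Theta(1/k)$.

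\medskip\noindent
\textbf{Lift-and-project relaxations.}
Feige~\cite{Fei97} constructed graphs on which the Lov\'asz theta function exceeds the independence number by a factor of $n/2^{O(\sqrt{\log n})}$. Tulsiani~\cite{Tul09} showed that a gap of $n/2^{O(\sqrt{\log n\log\log n})}$ survives $2^{\Omega(\sqrt{\log n\log\log n})}$ rounds of the Lasserre hierarchy. That hierarchy is at least as strong as the one of Lov\'asz and Schrijver~\cite{Lau03}, so the same lower bound applies to the latter.

\section{Rows of a semidefinite matrix}

Let $G=(V,E)$ be a graph with $n$ vertices. We write $x\sim y$ when $x$ and $y$ are adjacent; all sums over pairs of vertices are over ordered pairs. For a vector $w\in\mathbb R^V$ and a set $S\subseteq V$, let $w(S)=\sum_{x\in S}w(x)$. The row of a matrix $X$ indexed by $x$ is denoted $X_x$. Call a symmetric $V\times V$ matrix \emph{admissible} if it is positive semidefinite and $X_{xy}=0$ whenever $x\sim y$. For instance, $\mathbf 1_I\mathbf 1_I\T$ is admissible when $I$ is independent.

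Our independent sets will come from the following constructive form of a theorem of Motzkin and Straus~\cite{MS65}.

\begin{lemma}
\label{lem:ms}
Given a nonzero, nonnegative vector $w$, there is an independent set of size at least
\[
\frac{w(V)^2}{\sum_x w(x)^2+\sum_{x\sim y}w(x)w(y)} .
\]
If $w$ is rational, such a set can be found in polynomial time.
\end{lemma}

\begin{proof}
Suppose that two adjacent vertices $x$ and $y$ both have positive weight. The terms of the denominator that involve only these two vertices sum to $(w(x)+w(y))^2$. Hence, as weight is shifted between them, the denominator changes linearly, and we can move all of their weight to one of them without increasing it. After fewer than $n$ such moves, the support is an independent set $S$. The denominator is then $\sum_{x\in S}w(x)^2\ge w(V)^2/|S|$.
\end{proof}

The next lemma shows that the zeros that the edges force in an admissible matrix must be paid for by large entries elsewhere.

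\begin{lemma}
\label{lem:odd}
Let $q$ be a positive integer with $q\equiv 2\pmod 4$, let $X$ be admissible, and let $r$ be a vector for which $X-rr\T$ is positive semidefinite. Then for every $B\subseteq V$,
\[
\sum_{x,y\in B}X_{xy}^{\,q}\;\ge\;2^q\sum_{\substack{x,y\in B\\ x\sim y}}r(x)^q\,r(y)^q .
\]
\end{lemma}

\begin{proof}
Let $d=q/2$, an odd number. By the Schur product theorem, the matrix whose entries are the $d$th powers of those of $X-rr\T$ is positive semidefinite. Evaluate its quadratic form at the vector equal to $r(x)^d$ on $B$ and to zero elsewhere. With $u_{xy}=r(x)r(y)$, this gives
\[
\sum_{x,y\in B}\bigl(u_{xy}(X_{xy}-u_{xy})\bigr)^d\ge 0 .
\]
When $x\sim y$, the summand equals $-u_{xy}^{\,q}$. For the other pairs, including those with $x=y$, we use the inequality $u(z-u)\le z^2/4$, valid for all real $u$ and $z$. Odd powers preserve order, so each of these summands is at most $X_{xy}^{\,q}/2^q$. Rearranging gives the claim.
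\end{proof}

The factor $2^q$ cannot be increased. In a complete bipartite graph, take $B=V$, let $r$ be $1/2$ everywhere, and let $X_{xy}=1/2$ whenever $x$ and $y$ lie on the same side; then equality holds.

For the rest of this section and the next, fix a rational constant $0<\gamma<1/3$ and an integer $q\equiv2\pmod 4$ with $2\le q\le n$, and let
\[
p=\frac{q}{q-1},\qquad s=\frac12\left(\frac{2(1-\gamma)}{1+\gamma}\right)^{q}.
\]
A \emph{weighting} is a nonnegative rational vector $f$ with $\|f\|_p\le 1$. By H\"older's inequality, every weighting satisfies
\begin{equation}
\label{eq:cap}
f(V)\le n^{1/q}.
\end{equation}
Given a weighting $f$, we measure the size of the rows of a matrix $X$ by
\[
\varphi(X)=\sum_x f(x)\bigl(\|X_x\|_q+2X_{xx}\bigr)-(1+\gamma^2)\,f\T Xf .
\]

\begin{theorem}
\label{thm:round}
Given a weighting $f$ and a rational admissible matrix $X$ with $\varphi(X)<0$, we can find in polynomial time an independent set of size at least $s$.
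\end{theorem}

\begin{proof}
Since $\varphi(X)<0$, we have $f\T Xf>0$, and we may scale $X$ so that $f\T Xf=1$. Let $r=Xf$, so that $f\T r=1$. By the Cauchy--Schwarz inequality for the form $X$, every vector $v$ satisfies $(v\T r)^2\le v\T Xv$. Thus $X-rr\T$ is positive semidefinite, and in particular $X_{xx}\ge r(x)^2$. Let $t=1+\gamma$, and define
\[
B=\bigl\{x : 0<r(x)<t/2\ \text{ and }\ \|X_x\|_q<t\,r(x)\bigr\},\qquad \beta=\sum_{x\in B}f(x)r(x).
\]

We first show that $\beta$ is close to one or larger. Write $a(x)=\|X_x\|_q+2X_{xx}$. For every $x$, H\"older's inequality gives $a(x)\ge\|X_x\|_q\ge r(x)$. For $x\notin B$ we have the stronger bound $a(x)\ge t\,r(x)$. This is immediate if $r(x)\le0$ or if $\|X_x\|_q\ge t\,r(x)$, and if $r(x)\ge t/2$ it follows from $2X_{xx}\ge2r(x)^2$. Therefore
\[
1+\gamma^2>\sum_x f(x)a(x)\ge\beta+t(1-\beta)=1+\gamma(1-\beta),
\]
and so $\beta>1-\gamma$.

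Now let $w(x)=r(x)^q$ for $x\in B$ and $w(x)=0$ otherwise, and put $W=w(V)$. By H\"older's inequality again, $W\ge\beta^q>(1-\gamma)^q$. The first condition in the definition of $B$ gives
\[
\sum_x w(x)^2\le(t/2)^q\,W .
\]
The second condition and Lemma~\ref{lem:odd} give
\[
\sum_{x\sim y}w(x)w(y)\le2^{-q}\sum_{x\in B}\|X_x\|_q^q\le(t/2)^q\,W .
\]
Lemma~\ref{lem:ms} therefore yields an independent set of size at least $\frac12W(2/t)^q\ge s$. Membership in $B$ can be tested by comparing $q$th powers, so the whole computation takes polynomial time in rational arithmetic.
\end{proof}

\section{Independent set and reweighting}

If no admissible matrix has small rows, then the vectors that witness the large row norms can be chosen once for all matrices. These vectors solve the second half of our paired problem.

We use the ellipsoid method in the following standard form~\cite[Theorem~4.3.13]{GLS88}. Suppose that a convex body contains a given ball, lies within another given ball, and has a polynomial-time weak membership test. Suppose also that a convex function with a given Lipschitz bound can be evaluated to any precision in polynomial time. Then, for rational $\eta>0$, one can find in polynomial time a rational point of the body at which the function is within $\eta$ of its minimum over the body. (The cited theorem returns a nearly feasible point, which becomes feasible when moved slightly toward the center of the inner ball.)

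\begin{theorem}
\label{thm:pair}
Given $G$ and a weighting $f$, we can find in polynomial time one of the following:
\begin{enumerate}
\item an independent set of size at least $s$, or
\item a weighting $g_x$ for each vertex $x$, with entries that are multiples of $1/(2n)$, such that every independent set $I$ with $f(I)\ge1$ satisfies
\begin{equation}
\label{eq:gain}
\sum_{x\in I}f(x)\,g_x(I)\;\ge\;(1+\gamma^2)f(I)^2-3f(I).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal X$ be the set of admissible matrices of trace at most one. Let $\mathcal F$ be the set of real $V\times V$ matrices $F$ with $\|F_x\|_p\le1$ for every $x$. Both sets are compact and convex, and both meet the requirements of the ellipsoid method. Indeed, within the space of symmetric matrices that vanish on the edges, $\mathcal X$ contains the Frobenius ball of radius $1/(4n)$ about $1/(2n)$ times the identity; $\mathcal F$ contains the ball of radius $1/n$ about zero; and all entries of matrices in either set lie in $[-1,1]$. Define
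\[
L(F,X)=\sum_x f(x)\bigl(\langle F_x,X_x\rangle+2X_{xx}\bigr)-(1+\gamma^2)\,f\T Xf .
\]
This function is affine in each argument. The $p$-norm and $q$-norm are dual, so $\varphi(X)=\max_{F\in\mathcal F}L(F,X)$. In particular $\varphi$ is convex, with Lipschitz constant polynomial in $n$.

Let $\eta=1/(4n)$, and find a rational $X\in\mathcal X$ that minimizes $\varphi$ to within $\eta$. Run the procedure of Theorem~\ref{thm:round} on $X$, abandoning it if $f\T Xf=0$ or $B$ is empty. If it produces an independent set of size at least $s$, return that set.

Otherwise Theorem~\ref{thm:round} shows that $\varphi(X)\ge0$, and hence that $\varphi\ge-\eta$ throughout $\mathcal X$. Let $\psi(F)=\min_{Y\in\mathcal X}L(F,Y)$. By the minimax theorem,
\[
\max_{F\in\mathcal F}\psi(F)=\min_{Y\in\mathcal X}\varphi(Y)\ge-\eta .
\]
The function $\psi$ is concave, has polynomial Lipschitz constant, and can be evaluated to any precision by minimizing a linear function over $\mathcal X$. We can therefore find a rational $F\in\mathcal F$ with $\psi(F)\ge-2\eta$. Let $g_x(y)$ be $|F_{xy}|$ rounded down to a multiple of $1/(2n)$. Each $g_x$ is a weighting, and $g_x(S)\ge F_x(S)-1/2$ for every set $S$.

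Let $I$ be an independent set with $f(I)\ge1$. The matrix $Y=\mathbf 1_I\mathbf 1_I\T/|I|$ belongs to $\mathcal X$, so
\[
\sum_{x\in I}f(x)\bigl(F_x(I)+2\bigr)-(1+\gamma^2)f(I)^2=|I|\,L(F,Y)\ge-\frac12\ge-\frac{f(I)}2 .
\]
Substituting $F_x(I)\le g_x(I)+1/2$ gives~\eqref{eq:gain}.
\end{proof}

Inequality~\eqref{eq:gain} says that, if $x$ is drawn from $I$ in proportion to its weight, then the expected value of $g_x(I)$ is at least $(1+\gamma^2)f(I)-3$. The same weightings $g_x$ work for every $I$, so we can compute them without knowing which set we are looking for.

\section{Graphs with large independent sets}

We now solve the paired problem repeatedly. An independent set that contains a $1/k$ fraction of the vertices starts within a factor $k^{O(1)}$ of the bound~\eqref{eq:cap}, so its weight can be multiplied by a constant only $O(\log k)$ times.

\begin{theorem}
\label{thm:large}
For every constant $0<\epsilon<1$ there is an integer $K\ge 12$ with the following property. Given an integer $k\ge2$ and an $n$-vertex graph $G$ with $\alpha(G)\ge n/k$, we can find an independent set of size at least
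\[
\frac1{32}\,n^{(1-\epsilon)/\log(Kk)},
\]
either deterministically in time $n^{O(\log k)}$, or with probability at least $1-e^{-n}$ in time $k^{O(\log k)}n^{O(1)}$.
\end{theorem}

\begin{proof}
Choose a rational $0<\gamma<1/3$ with $2(1-\gamma)/(1+\gamma)\ge2^{1-\epsilon}$, and let $K=\lceil12/\gamma^2\rceil$. If $n<(Kk)^2$, a single vertex meets the bound. Otherwise, let $q$ be the largest integer with $q\equiv2\pmod4$ and $(Kk)^q\le n$. Then $n<(Kk)^{q+4}$, and so
\[
s\ge2^{(1-\epsilon)q-1}\ge\frac1{32}\,n^{(1-\epsilon)/\log(Kk)} .
\]
Let $M=(Kk)^3$. As $q+4\le3q$, inequality~\eqref{eq:cap} shows that every weighting has total weight at most $M$. Let $T$ be the least integer with $(1+\gamma^2/2)^T\ge M$, so that $T=O(\log k)$.

A \emph{trial} begins with the vector $f$ that equals $Kk/n$ at every vertex. This is a weighting, because its $p$-norm is $Kk/n^{1/q}\le1$. The trial then performs the following step up to $T$ times, stopping early if $f=0$. Apply Theorem~\ref{thm:pair} to $f$. If it returns an independent set, the trial succeeds and ends. If it returns weightings, choose a vertex $x$ with probability $f(x)/f(V)$ and replace $f$ by $g_x$.

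For the analysis, fix an independent set $I$ with $|I|\ge n/k$. Initially $f(I)\ge K$. Consider any step that begins with $f(I)\ge K$ and in which Theorem~\ref{thm:pair} returns weightings. By the choice of $K$ we have $3f(I)\le\gamma^2f(I)^2/4$, so~\eqref{eq:gain} implies
\[
\sum_{x\in I}f(x)\,g_x(I)\ge\Bigl(1+\frac{3\gamma^2}4\Bigr)f(I)^2 .
\]
Call a vertex $x\in I$ \emph{good} if $g_x(I)\ge(1+\gamma^2/2)f(I)$, and let $J$ be the set of good vertices. The other vertices of $I$ contribute at most $(1+\gamma^2/2)f(I)^2$ to the sum, and the good ones contribute at most $Mf(J)$. Hence
\[
Mf(J)\ge\gamma^2f(I)^2/4\ge1 ,
\]
and the step chooses a good vertex with probability $f(J)/f(V)\ge M^{-2}$. A good choice preserves the condition $f(I)\ge K$.

It follows that, with probability at least $M^{-2T}$, every choice made in a trial is good. But $T$ good choices would produce a weighting with $f(I)\ge KM>M$, which is impossible. A trial that makes only good choices must therefore succeed. We run $nM^{2T}=n\,k^{O(\log k)}$ independent trials; the probability that all of them fail is at most $e^{-n}$. Every weighting used has entries that are multiples of $1/(2n)$, so each step takes time $n^{O(1)}$.

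For the deterministic algorithm, try all of the at most $n^T$ sequences of choices.
\end{proof}

\section{Clique and independent set}

An approximation algorithm benefits from a further tradeoff. When $k$ is small, Theorem~\ref{thm:large} finds a large independent set, and when $k$ is large, the optimum is small. The two effects balance at $\log k\approx\sqrt{\log n}$, where the randomized running time is still polynomial.

\begin{theorem}
\label{thm:rand}
For every constant $\epsilon>0$, maximum independent set and maximum clique can be approximated in randomized polynomial time to within a factor of $O(n/2^{(2-\epsilon)\sqrt{\log n}})$.
\end{theorem}

\begin{proof}
By complementation it suffices to treat independent sets, and we may assume that $\epsilon<1$ and $n\ge2$. For each $j=1,\dots,\lceil2\sqrt{\log n}\rceil$, run the randomized algorithm of Theorem~\ref{thm:large} with parameters $\epsilon/2$ and $k=2^j$. Return the largest independent set found, or a single vertex if none is found. Each run takes time $2^{O(j^2)}n^{O(1)}=n^{O(1)}$.

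If $\alpha(G)\le n/2^{2\sqrt{\log n}}$, then any vertex achieves the claimed ratio. Otherwise, one of the values of $j$ that we try satisfies $n/2^j\le\alpha(G)\le2n/2^j$. Let $h=j+\log K$. With high probability the ratio is at most
\[
\frac{64Kn}{2^{\,h+(1-\epsilon/2)(\log n)/h}} .
\]
By the inequality of arithmetic and geometric means, the exponent in the denominator is at least $2\sqrt{(1-\epsilon/2)\log n}\ge(2-\epsilon)\sqrt{\log n}$.
\end{proof}

The deterministic algorithm of Theorem~\ref{thm:large} gives the same ratio in time $n^{O(\sqrt{\log n})}$. To bring this down to polynomial time, we apply it to small pieces of the graph.

\begin{theorem}
\label{thm:det}
For every constant $c>0$, maximum independent set and maximum clique can be approximated in deterministic polynomial time to within a factor of $O(n/2^{c(\log n)^{1/3}})$.
\end{theorem}

\begin{proof}
Let $\ell=\lceil c(\log n)^{1/3}\rceil$ and $k=2^\ell$, take $K$ from Theorem~\ref{thm:large} with $\epsilon=1/2$, and let $N=(Kk)^{2\ell}$. Since $\log N=O((\log n)^{2/3})$, we may assume that $N\le n$. Partition the vertices into blocks with between $N$ and $2N$ vertices each, and run the deterministic algorithm on each block. The time per block is $N^{O(\ell)}=2^{O(\ell^3)}=n^{O(1)}$.

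If $\alpha(G)<n/k$, a single vertex has ratio at most $n/2^\ell$. Otherwise, a maximum independent set contains at least a $1/k$ fraction of some block. In that block we find an independent set of size at least $N^{1/(2\log(Kk))}/32=2^\ell/32$, for a ratio of at most $32n/2^\ell$.
\end{proof}

\section{Coloring}

As in earlier coloring algorithms, we repeatedly find an independent set among the uncolored vertices and give it a new color. When the subroutine is randomized, we repeat each call $n$ times, so that all calls succeed with high probability even on small subgraphs.

\begin{theorem}
\label{thm:color}
For all constants $\epsilon,c>0$, graph coloring can be approximated to within a factor of $O(n/2^{(2-\epsilon)\sqrt{\log n}})$ in randomized polynomial time, and to within a factor of $O(n/2^{c(\log n)^{1/3}})$ in deterministic polynomial time.
\end{theorem}

\begin{proof}
Suppose that we can approximate independent set in $m$-vertex graphs to within $O(m/h(m))$, where $h$ is nondecreasing. Let $\chi$ be the chromatic number of $G$. Any $m$ vertices of $G$ include an independent set of size at least $m/\chi$, so we can find one of size $\Omega(h(m)/\chi)$ among them. Remove such sets until at most $m_0$ vertices remain, and give each remaining vertex its own color. This uses $O(\chi n/h(m_0))+m_0$ colors, for a ratio of $O(n/h(m_0)+m_0)$.

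For the first bound, assume $\epsilon<1$ and use Theorem~\ref{thm:rand} with $m_0=n/2^{2\sqrt{\log n}}$. For $n\ge16$ we have $\sqrt{\log m_0}\ge\sqrt{\log n}-2$, and so $h(m_0)\ge h(n)/16$. For the second, use Theorem~\ref{thm:det} with the constant $2c$ and with $m_0=\sqrt n$.
\end{proof}

\begin{theorem}
\label{thm:kcolor}
Let $\epsilon$ and $K$ be as in Theorem~\ref{thm:large}. Given $k\ge2$ and a $k$-colorable graph with $n$ vertices, we can find a coloring with at most $64\,n^{1-(1-\epsilon)/\log(Kk)}$ colors, in deterministic time $n^{O(\log k)}$ or in randomized time $k^{O(\log k)}n^{O(1)}$.
\end{theorem}

\begin{proof}
Let $\lambda=(1-\epsilon)/\log(Kk)$, which is less than $1/2$. When $m$ vertices remain uncolored, they include an independent set of size at least $m/k$, so Theorem~\ref{thm:large} supplies a color class of size at least $m^\lambda/32$. Divide the unit cost of each color equally among its vertices. The $i$th vertex from the end of the coloring order is colored when $m\ge i$, and so pays at most $32i^{-\lambda}$. The number of colors is thus at most $\sum_{i=1}^n32i^{-\lambda}\le32n^{1-\lambda}/(1-\lambda)\le64n^{1-\lambda}$.
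\end{proof}

\section{Lift-and-project relaxations}

Lemmas~\ref{lem:ms} and~\ref{lem:odd} also bound the integrality gap of a standard relaxation. Let $P_0$ be the set of vectors $\pi\in[0,1]^V$ with $\pi(x)+\pi(y)\le1$ whenever $x\sim y$. Let $P_t\subseteq P_0$ be the result of applying the operator $N_+$ of Lov\'asz and Schrijver~\cite{LS91} to it $t$ times. We need only the following consequence of the definition. If $\pi\in P_t$ with $t\ge1$, then there is a symmetric matrix $X$ with diagonal $\pi$ such that $X-\pi\pi\T$ is positive semidefinite and each row has the form $X_x=\pi(x)\,\pi_x$ with $\pi_x\in P_{t-1}$. Such a matrix is admissible: its entries are nonnegative, and $X_{xx}+X_{xy}\le\pi(x)=X_{xx}$ when $x\sim y$.

\begin{theorem}
\label{thm:ls}
Let $0<\epsilon<1$ and $k\ge1$, and let $t>(\log k)/\epsilon$ be an integer. If some $\pi\in P_t$ has $\pi(V)\ge n/k$, then $\alpha(G)\ge\frac1{32}\,n^{(1-\epsilon)/\log(2k)}$.
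\end{theorem}

\begin{proof}
The claim is trivial if $n<(2k)^2$. Otherwise, let $q$ be the largest integer with $q\equiv2\pmod4$ and $(2k)^q\le n$, and write $\alpha=\alpha(G)$. It suffices to derive a contradiction from the assumption that $2\alpha<2^{(1-\epsilon)q}$. Define $\Phi(\sigma)=\sum_x\sigma(x)^q$. By convexity, $\Phi(\pi)\ge n/k^q\ge2^q>2\alpha$.

Consider any $\sigma\in P_j$ with $j\ge1$ and $\Phi(\sigma)\ge2\alpha$, together with its matrix $X$ and its vectors $\sigma_x\in P_{j-1}$. Let $w(x)=\sigma(x)^q$. Since $\sum_xw(x)^2\le\Phi(\sigma)$, Lemma~\ref{lem:ms} gives
\[
\sum_{x\sim y}w(x)w(y)\ge\frac{\Phi(\sigma)^2}{\alpha}-\Phi(\sigma)\ge\frac{\Phi(\sigma)^2}{2\alpha}.
\]
Lemma~\ref{lem:odd}, with $r=\sigma$ and $B=V$, then gives
\[
\sum_xw(x)\,\Phi(\sigma_x)=\sum_{x,y}X_{xy}^{\,q}\ge\frac{2^q\,\Phi(\sigma)^2}{2\alpha}\ge2^{\epsilon q}\,\Phi(\sigma)^2 .
\]
As $w(V)=\Phi(\sigma)$, some $x$ has $\Phi(\sigma_x)\ge2^{\epsilon q}\Phi(\sigma)$. Applying this $t$ times, starting from $\pi$, we reach a vector in $P_0$ at which $\Phi$ is at least $2^{\epsilon qt}n/k^q>n$. But $\Phi\le n$ on $[0,1]^V$.
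\end{proof}

\begin{corollary}
\label{cor:gap}
For every constant $0<\epsilon<1$ and every integer $t>4\sqrt{\log n}/\epsilon$,
\[
\max_{\pi\in P_t}\pi(V)\le\frac{64\,n}{2^{(2-\epsilon)\sqrt{\log n}}}\;\alpha(G).
\]
\end{corollary}

\begin{proof}
Write the maximum as $n/k$. If $\log k\ge2\sqrt{\log n}$, the bound follows from $\alpha(G)\ge1$. Otherwise Theorem~\ref{thm:ls} applies with parameter $\epsilon/2$. With $h=\log(2k)$, it bounds the ratio of $n/k$ to $\alpha(G)$ by $64n/2^{\,h+(1-\epsilon/2)(\log n)/h}$. As in the proof of Theorem~\ref{thm:rand}, this exponent is at least $(2-\epsilon)\sqrt{\log n}$.
\end{proof}

\end{document}
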